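# Finite extensions of CAT(0) groups and spherical Artin groups need not be CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mapping class group of the five-punctured sphere is not CAT(0), although it has a CAT(0) subgroup of index five. We show that the spherical Artin groups of types $D_n$ ($n\ge4$), $E_6$, $E_7$ and $E_8$ are not CAT(0), and we determine which mapping class groups of closed or punctured orientable surfaces are CAT(0). Finally, we prove that the $n$-strand braid group is CAT(0) if and only if the orthoscheme complex of the noncrossing partition lattice $NC_n$ is CAT(0).

## 1. Introduction

A group is *CAT(0)* if it acts geometrically (properly and cocompactly by isometries) on a CAT(0) space. Charney [Ch] asked which Artin groups are CAT(0). The best previous results on this and related questions are the following.

- The braid group $B_n$ is CAT(0) for $n\le7$. This is due to Brady [Bra] for $n=4$, Brady–McCammond [BM] for $n=5$, Haettel–Kielak–Schwer [HKS] for $n=6$, and Jeong [J] for $n=7$. The method is to verify a sufficient condition from [BM], namely that the orthoscheme complex $|NC_n|$ is CAT(0).
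- Spherical Artin groups on three generators are CAT(0) [Bra]. In type $D_4$ the orthoscheme metric is not CAT(0) [BM], which leaves open whether some other space works. A recent preprint of OpenAI [O] gives an Artin group that is not CAT(0). It has 116 generators and is not spherical.
- Kapovich and Leeb [KL] ruled out proper semisimple CAT(0) actions of mapping class groups in genus at least three, by a method that also covers cases in genus two with boundary. In contrast, Bridson [Bri] constructed such an action for the closed surface of genus two.
- It is a long-standing question whether every virtually CAT(0) group is CAT(0). See [AHV] for a recent partial result.

Let $S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures. Write $\mathrm{Mod}$ for its orientation-preserving mapping class group, and $\mathrm{PMod}$ for the subgroup fixing each puncture. The group $\bar B_n=B_n/Z(B_n)$ is the stabiliser of a puncture $\infty$ in $\mathrm{Mod}(S_{0,n+1})$.

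**Theorem A.** *The group $\mathrm{Mod}(S_{0,5})$ is not CAT(0), although its index five subgroup $\bar B_4$ is. There are also torsion-free groups that are virtually CAT(0) but not CAT(0).*

**Theorem B.** *The spherical Artin groups of types $D_n$ ($n\geq 4$), $E_6$, $E_7$ and $E_8$ are not CAT(0). More generally, no Artin group of type FC with a standard parabolic subgroup of type $D_4$ is CAT(0).*

**Theorem C.** *The group $\mathrm{Mod}(S_{g,n})$ is CAT(0) if and only if $3g-3+n\le1$ or $(g,n)=(1,2)$.*

**Theorem D.** *For each $n$, the braid group $B_n$ is CAT(0) if and only if $|NC_n|$ is CAT(0).*

No assumption is made on the dimension or structure of the CAT(0) space.

We do not decide whether $B_n$ is CAT(0) for $n\ge8$. Theorem D shows that this question is equivalent to the Brady–McCammond conjecture, so for each $n$ it is a question about one finite complex. We also leave open the types $F_4$ and $H_4$.

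The proofs have two ingredients. In any geometric action of $\bar B_n$, the angles between commuting Dehn twists are completely determined (Section 3). In any geometric action of a mapping class group, the multitwist directions form a convex subset of the Tits cone (Section 4). Theorem A needs only the first.

## 2. The translation form

Let $G$ act geometrically on a CAT(0) space $X$, and let $|g|$ denote translation length. For commuting $g,h$ put
$$\langle g,h\rangle=\tfrac12\left(|gh|^2-|g|^2-|h|^2\right).$$
We use the following standard facts [BH, II.6–II.9], [R].

**(F1)** The form is invariant under conjugation. On a free abelian subgroup $A$ it defines an inner product on $A\otimes\mathbb R$, whose angles are the Tits angles between attracting endpoints. For each $g$, the map $\langle g,\cdot\rangle$ is a homomorphism on the centraliser $C(g)$.

**(F2)** If $A$ is free abelian of rank $k$, then $\mathrm{Min}(A)=\mathbb R^k\times Y$. The centraliser of $A$ has finite index in the normaliser $N(A)$, which acts geometrically on $\mathrm{Min}(A)$. The group $N(A)/A$ acts geometrically on $Y$. For elements centralising $A$, the form of this action is obtained by projecting orthogonally to $A$.

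Thus being CAT(0) passes to centralisers of free abelian subgroups and to quotients by normal free abelian subgroups. It also passes to finite index subgroups and, by taking fixed sets, to quotients by finite normal subgroups.

**(F3)** The Tits boundary of $X$ is CAT(1). A nonconstant closed local geodesic in a CAT(1) space has length at least $2\pi$.

## 3. Rigidity of angles in braid groups

Let $n\ge4$ and let $\bar B_n$ act geometrically on a CAT(0) space. Let $\sigma_i$ be the standard generators and $\varepsilon:B_n\to\mathbb Z$ the exponent sum. Let $z_j=(\sigma_1\cdots\sigma_{j-1})^j$ be the Dehn twist around the first $j$ punctures. Put
$$\kappa_j=\frac{|z_j|^2}{j^2(j-1)^2},\qquad p=\langle\sigma_1,\sigma_3\rangle .$$
Thus $\kappa_2=|\sigma_1|^2$ and $\kappa_n=0$. Any two half-twists about disjoint arcs have pairing $p$, since all such pairs are conjugate.

Every homomorphism $B_j\to\mathbb R$ is a multiple of $\varepsilon$, so (F1) gives
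$$\langle z_j,g\rangle=j(j-1)\,\kappa_j\,\varepsilon(g)\qquad(g\in B_j).\tag{1}$$
For $2\le j\le n-2$ we have the lantern relation
$$z_{j+2}=z_{j+1}\,\sigma_{j+1}\,z_j^{-1}z_{j+1}\,\sigma_{j+1},$$
and each factor commutes with $\sigma_1$. Pairing with $\sigma_1$ shows that $j(j-1)\kappa_j$ has second difference $2p$. Equivalently,
$$j\mapsto j(j-1)(\kappa_j-p)\ \text{ is affine on } \{2,\dots,n\}.\tag{2}$$

Linear computations of this kind appear in [CP] and [O]. They leave one parameter besides the scale, which the next lemma removes. For two-dimensional spaces, rigidity of $\bar B_4$ is due to Crisp and Paoluzzi [CP].

**Lemma 3.1.** *In every geometric action of $\bar B_4$ on a CAT(0) space, $\kappa_3=\kappa_2/4$ and $p=-\kappa_2/2$.*

*Proof.* Consider the cyclic sequence
$$g_1=\sigma_1^2,\quad g_2=(\sigma_1\sigma_2)^3,\quad g_3=\sigma_2^2,\quad g_4=(\sigma_2\sigma_3)^3,\quad g_5=\sigma_3^2.$$
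These are Dehn twists about curves enclosing the punctures $12$, $123$, $23$, $234$ and $34$. Consecutive curves are disjoint, and the other pairs intersect.

Put $y=\sqrt{\kappa_3/\kappa_2}>0$. By (1), the angle between $g_i$ and $g_{i+1}$ for $1\le i\le4$ is $\theta=\arccos y<\pi/2$. By (2) and $\kappa_4=0$ we have $p=\kappa_2-6\kappa_3$. So the angle $\psi$ between $g_5$ and $g_1$ satisfies
$$\cos\psi=1-6y^2.$$

Choose one of the two endpoints of each $g_i$, and join consecutive points in the boundary of a flat for $\langle g_i,g_{i+1}\rangle$. We claim that this pentagon is a closed local geodesic in the Tits boundary.

Write $\mathrm{Min}(g_i)=\mathbb R\times Y$. The group $C(g_i)/\langle g_i\rangle$ contains the free group $\mathrm{PMod}(S_{0,4})$ with finite index. Hence $Y$ is Gromov hyperbolic, and the Tits boundary of $\mathrm{Min}(g_i)$ is the spherical suspension of a discrete set. The twists $g_{i-1}$ and $g_{i+1}$ do not commute in this free group, so they have four distinct endpoints in $\partial Y$. The two sides of the pentagon at the chosen pole therefore lie on different meridians. As $\mathrm{Min}(g_i)$ is convex, the claim follows.

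Apply (F3), first to the five attracting endpoints, and then with $g_1$ replaced by $g_1^{-1}$:
$$4\theta+\psi\ge2\pi,\qquad 3\theta+(\pi-\theta)+(\pi-\psi)\ge2\pi .$$
The second inequality says that $\psi\le2\theta$. Together with the first it gives $\theta\ge\pi/3$, so $y\le1/2$.

The first inequality also gives $0<2\pi-4\theta\le\psi\le\pi$. Taking cosines,
$$1-6y^2\le\cos4\theta=1-8y^2+8y^4 ,$$
so $y\ge1/2$. Hence $y=1/2$ and $\cos\psi=-1/2$. ∎

**Proposition 3.2.** *In every geometric action of $\bar B_n$ on a CAT(0) space, with $n\ge4$, there is $c>0$ such that*
$$\kappa_j=c\Big(\frac1{j-1}-\frac1{n-1}\Big),\qquad p=-\frac c{n-1}.$$

*Proof.* Let $A=\langle z_4,\dots,z_{n-1}\rangle$, which is trivial if $n=4$. Then $C(A)/A=\bar B_4$. By (1), the orthogonal projection of $g\in B_4$ to $A\otimes\mathbb R$ is $\varepsilon(g)z_4/12$. So the action of $\bar B_4$ given by (F2) has form $\langle g,h\rangle-\varepsilon(g)\varepsilon(h)\kappa_4$. Lemma 3.1 yields
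$$\kappa_3-\kappa_4=\tfrac14(\kappa_2-\kappa_4),\qquad p-\kappa_4=-\tfrac12(\kappa_2-\kappa_4).$$
Put $c=\kappa_2-p>0$. Then $\kappa_3-p=c/2$, so the affine function in (2) is $j\mapsto cj$. Finally, $\kappa_n=0$ determines $p$. ∎

**Corollary 3.3.** *For $n\ge4$, the group $\mathrm{Mod}(S_{0,n+1})$ is not CAT(0).*

*Proof.* Restrict a geometric action to $\bar B_n$. Proposition 3.2 gives $|z_{n-1}|=\frac{n-1}2|z_2|$. But $z_2$ and $z_{n-1}$ are conjugate in $\mathrm{Mod}(S_{0,n+1})$, because each twists about the boundary of a twice-punctured disc. This is a contradiction. ∎

*Proof of Theorem A.* The group $\bar B_4$ is CAT(0) by [Bra] and (F2), so Corollary 3.3 gives the first statement.

For the second, take a Bieberbach group $\Gamma$ with lattice $\mathbb Z^k$ and holonomy group $\mathfrak S_5$ [AK]. Let $H$ be the fibre product of $\Gamma$ and $\mathrm{Mod}(S_{0,5})$ over $\mathfrak S_5$. It maps onto $\Gamma$ with torsion-free kernel $\mathrm{PMod}(S_{0,5})$, so it is torsion-free. It contains the CAT(0) group $\mathbb Z^k\times\mathrm{PMod}(S_{0,5})$ with finite index. It is not CAT(0), by (F2), since $H/\mathbb Z^k=\mathrm{Mod}(S_{0,5})$. ∎

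## 4. The twist cone is CAT(0)

Let $S=S_{g,n}$ with $3g-3+n\ge2$. Suppose that $\mathrm{PMod}(S)$ acts geometrically on a CAT(0) space $X$. Curves are isotopy classes of essential simple closed curves, and $T_\alpha$ is the Dehn twist about $\alpha$.

The *twist cone* $\mathcal T$ is the set of formal sums $\sum u_\alpha T_\alpha$ with real coefficients and support a multicurve. For a pants decomposition $P$, give the subspace $\mathbb R^P\subset\mathcal T$ the inner product of (F1). Give $\mathcal T$ the resulting path metric.

Then $\mathcal T$ is the Euclidean cone over a piecewise spherical complex $\Lambda$ with finitely many shapes. The vertices of $\Lambda$ are the signed curves $\pm\alpha$, and its simplices are the signed multicurves.

**Theorem 4.1.** *The cone $\mathcal T$ embeds isometrically in the Tits cone of $X$. Hence $\mathcal T$ is CAT(0) and $\Lambda$ is CAT(1).*

### 4.1. Preliminaries

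The Tits cone $Z$ is the space of constant speed rays $\xi:[0,\infty)\to X$ modulo bounded distance, with metric $\lim d(\xi(t),\eta(t))/t$. It is CAT(0).

For a multicurve $A$, let $X_A=\bigcap_{\alpha\in A}\mathrm{Min}(T_\alpha)$, with $X_\emptyset=X$. Let $Z_A\subset Z$ be the closed convex set of rays in $X_A$. Then $Z_A=\bigcap_{\alpha\in A} Z_\alpha$. By convexity of the distance to $X_\alpha$, the function
$$\delta_\alpha(\xi)=\lim_{t\to\infty} d(\xi(t),X_\alpha)/t$$
is well defined and vanishes exactly on $Z_\alpha$. It is 1-Lipschitz. If $P$ is a pants decomposition, then $Z_P=\mathbb R^P$ by (F2).

A *domain* is a connected essential subsurface of $S$ other than a pair of pants. We allow $S$ itself, and we allow annuli, for which $\partial V$ means the core curve. We write $V\subsetneq W$ if $V$ is a proper domain of $W$; this excludes annuli parallel to $\partial W$. A multicurve *cuts* $V$ if it cannot be isotoped off $V$.

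Identify $X$ with the marking graph by a coarsely equivariant quasi-isometry. By (F2), $X_A$ corresponds to the set of markings whose base contains $A$. The error is uniformly bounded, since there are finitely many orbits of multicurves.

Let $d_V$ and $D_V$ be the distances between subsurface projections to the curve graph and to the marking graph of $V$. For an annulus, $D_V=d_V$. Write $[r]_K=r$ if $r\ge K$, and $[r]_K=0$ otherwise. The symbol $\asymp$ denotes equality up to uniform additive and multiplicative constants. We use the following results, valid for every sufficiently large $K$.

**(M1)** [MM2] The projections are uniformly coarsely Lipschitz, $D_S\asymp d$, and
$$D_W(x,y)\asymp\sum_{V\subseteq W}[d_V(x,y)]_K.$$

**(M2)** [BeM], [BKMM] We have
$$d(x,X_A)\asymp\sum_{V\text{ cut by }A}[d_V(x,A)]_K.$$
In particular, $X_A$ has uniformly bounded $d_V$-diameter when $A$ cuts $V$.

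**(M3)** [Be], [MM2] There is a constant $K_0$ with the following two properties. If $\partial U$ cuts $V$ and $\partial V$ cuts $U$, then $\min\{d_U(x,\partial V),d_V(x,\partial U)\}\le K_0$. If $V\subsetneq U$, and every vertex of a geodesic joining the projections of $x$ and $y$ in the curve graph of $U$ cuts $V$, then $d_V(x,y)\le K_0$.

Say that a ray $\xi$ is *bounded in $V$* if $d_V(\xi(0),\xi(t))$ is bounded. Put
$$m_W(\xi)=\limsup_{t\to\infty}D_W(\xi(0),\xi(t))/t.$$
By (M1), the functions $m_W$ are $L$-Lipschitz on $Z$ for a uniform $L$.

Part (a) of the next lemma is a form of the local constancy of projections used in [Be] and [BeM].

**Lemma 4.2.**

(a) *There is $C$ such that $d_V(x,y)\le C$ whenever $\alpha\subset\partial V$ and $d(x,X_\alpha)>C\,d(x,y)+C$.*

(b) *If $\xi$ is bounded in every $V\subseteq W$, then $D_W(\xi(0),\xi(t))$ is bounded.*

(c) *If $W$ is not an annulus, $\xi\in Z_{\partial W}$ and $m_W(\xi)=0$, then $\xi\in Z_\beta$ for every essential curve $\beta$ of $W$.*

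*Proof.* (a) Fix $K$ much larger than $K_0$. Suppose that $d_U(x,y)\ge d_U(x,\alpha)/3$ for every $U$ cut by $\alpha$ with $d_U(x,\alpha)\ge3K$. Then (M1) and (M2) give $d(x,X_\alpha)\le C\,d(x,y)+C$ for a uniform $C$.

So under the hypothesis there is a domain $U$ cut by $\alpha$ with $d_U(x,\alpha)\ge3K$ and $d_U(x,y)<d_U(x,\alpha)/3$. In the curve graph of $U$, a geodesic from $x$ to $y$ stays at distance at least $K$ from $\alpha$. If $V\subsetneq U$, the second part of (M3) bounds $d_V(x,y)$. Otherwise $\partial U$ cuts $V$, and the first part shows that $x$ and $y$ both project near $\partial U$ in $V$. Enlarge $C$ accordingly.

(b) This is trivial for annuli. For other $W$, suppose that $D_W$ is unbounded along $\xi$. Then the projected markings of $W$ contain infinitely many distinct curves $\gamma_k$. Pass to a subsequence whose geodesic representatives have a Hausdorff limit.

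If the limit contains a minimal lamination other than a closed curve, let $V$ be the domain it fills. Otherwise some leaf spirals onto a closed leaf, and we let $V$ be the annulus about that closed leaf. In both cases the projections of the $\gamma_k$ to $V$ are unbounded. In the first case this is the standard Kobayashi–Luo argument (see [MM1]). In the second, $\gamma_k$ crosses the core at angles tending to zero. Hence $\xi$ is not bounded in $V$.

(c) Represent $\xi$ by a ray in $X_{\partial W}$ starting in $X_{\partial W\cup\beta}$. A domain cut by $\beta$ is either contained in $W$ or cut by $\partial W$. In the latter case $d_V(\xi(t),\beta)$ is uniformly bounded. So (M1) and (M2) bound $d(\xi(t),X_\beta)$ by an affine function of $D_W(\xi(0),\xi(t))$. Thus $\delta_\beta(\xi)=0$. ∎

### 4.2. Proof of Theorem 4.1

Let $\gamma:[0,\ell]\to Z$ be a unit speed geodesic with endpoints in $\bigcup_PZ_P$. In Steps 1–4 we show that $\gamma$ stays in this union.

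**Step 1.** *If $\gamma(s)$ is not bounded in $V$, then $\gamma(s)\in Z_{\partial V}$.*

Suppose that $\gamma(s)\notin Z_\alpha$ for some $\alpha\subset\partial V$. Since $Z_\alpha$ is convex, the segment from $\gamma(s)$ to one of the endpoints, say $\eta\in Z_P$, misses $Z_\alpha$. Then $\alpha\notin P$, so $P$ cuts $V$ and $\eta$ is bounded in $V$.

By compactness, $\delta_\alpha\ge\epsilon>0$ on this segment. Divide it into finitely many steps of length less than $\epsilon/C$. For consecutive division points $\zeta,\zeta'$, Lemma 4.2(a) gives $d_V(\zeta(t),\zeta'(t))\le C$ for all large $t$. Hence $\gamma(s)$ is bounded in $V$.

**Step 2.** *Active domains.*

Call a non-annular domain $W$ *active at $s$* if $\gamma(s)\in Z_{\partial W}$, but $\gamma(s)\notin Z_\beta$ for every essential curve $\beta$ of $W$. Declare annuli to be always active. Lemma 4.2(c) and Step 1 give:

> $(*)$ If a non-annular $W$ is active at $s$, then $m_W(\gamma(s))>0$, and $\gamma(s)$ is bounded in every $V\subsetneq W$.

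Put $\mu_W(s)=m_W(\gamma(s))$ if $W$ is active at $s$, and $\mu_W(s)=0$ otherwise. We claim that there is a uniform $C'$ with
$$m_W(\gamma(s))\le C'\sup_{V\subseteq W}\mu_V(s).\tag{3}$$

We may assume that $W$ is not an annulus. Let $A$ be a maximal multicurve, possibly empty, with $\gamma(s)\in Z_A$. Represent $\gamma(s)$ by a ray $\xi$ in $X_A$. Let $V_1,\dots,V_k$ be the annuli about the curves of $A$ together with the components of $S\setminus A$ that are not pants. They are all active, and $k$ is bounded in terms of $S$.

Apply (M1) to $D_W(\xi(0),\xi(t))$. For a large uniform $K$, the domains cut by $A$ contribute nothing. Every other domain lies in some $V_i$, and there are two cases.

- If $V_i\subseteq W$, the domains in $V_i$ contribute $\asymp D_{V_i}(\xi(0),\xi(t))$.
- If $V_i\not\subseteq W$ and the two have a common subdomain, then $V_i$ is not an annulus and $\partial W$ cuts it. Let $\beta$ be a curve in the projection of $\partial W$ to $V_i$. Every common subdomain is the annulus about $\beta$ or lies in a component of $V_i\setminus\beta$. By $(*)$ and Lemma 4.2(b), their total contribution is bounded in $t$.

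Dividing by $t$ proves (3).

**Step 3.** *The functions $\mu_W$ are uniformly Lipschitz.*

We induct on the complexity of $W$, starting with annuli, where $\mu_W=m_W\circ\gamma$. Suppose that $\mu_V$ is $L'$-Lipschitz for all $V\subsetneq W$. We need only compare parameters $s,s'$ such that $W$ is active at $s$ and not at $s'$.

By $(*)$ and Lemma 4.2(b), $\mu_V(s)=0$ for all $V\subsetneq W$. So $\mu_V(s')\le L'|s-s'|$ for these $V$, while $\mu_W(s')=0$. Now (3) gives
$$\mu_W(s)\le m_W(\gamma(s'))+L|s-s'|\le(C'L'+L)|s-s'|.$$

**Step 4.** *No non-annular domain is ever active.*

Let $W$ be non-annular. Every pants decomposition cuts $W$, so the endpoints of $\gamma$ are bounded in $W$. By $(*)$ and Lemma 4.2(b), $W$ is not active at either endpoint.

Suppose that $W$ is active somewhere, and let $(s_0,s_1)$ be a component of the open set $\{\mu_W>0\}$. On this interval, $\gamma(s)\in Z_{\partial W}$ and $m_W(\gamma(s))=\mu_W(s)$. By continuity, $\gamma(s_i)\in Z_{\partial W}$ and $m_W(\gamma(s_i))=0$ for $i=0,1$. By Lemma 4.2(c), both points lie in $Z_\beta$ for any essential curve $\beta$ of $W$. By convexity, so does the segment between them. This contradicts the activity of $W$.

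Thus a maximal multicurve $A$ with $\gamma(s)\in Z_A$ is always a pants decomposition, and $\bigcup_PZ_P$ is convex.

**Step 5.** *The metrics agree.*

The natural surjection $\iota:\mathcal T\to\bigcup_PZ_P$ is isometric on each $\mathbb R^P$, so it is 1-Lipschitz. Along the ray $\iota(u)$, the twisting about $\alpha$ at time $t$ is $tu_\alpha+O(1)$. By (M1),
$$|u_\alpha-v_\alpha|\le L\,d(\iota u,\iota v).$$
Also $d_{\mathcal T}(u,v)\le\sum_\alpha|u_\alpha-v_\alpha|\,|T_\alpha|$, and this sum has a bounded number of nonzero terms. Hence $\iota$ is bi-Lipschitz.

So $\iota^{-1}\gamma$ is a Lipschitz path. Its domain is covered by the countably many closed intervals $\gamma^{-1}(Z_P)$, and in the interior of each it has unit speed. It therefore has length $\ell$, and $\iota$ is isometric. Since $\mathcal T$ is now CAT(0), its link $\Lambda$ is CAT(1) [BH, II.3.14]. ∎

## 5. The three-punctured torus

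We use two isomorphisms from [So]:
$$\mathrm{PMod}(S_{1,2})\cong\bar B_4,\qquad \mathrm{PMod}(S_{1,3})\cong A(D_4)/Z(A(D_4)).$$
In the first, $\sigma_1,\sigma_2,\sigma_3$ are the twists about a chain of three curves.

**Theorem 5.1.** *The group $\mathrm{PMod}(S_{1,3})$ is not CAT(0).*

We will find a short hexagon in $\Lambda$. It is modelled on the short spindles of [BM]. A hexagon of the same form is used in [O], where the contradiction comes from a two-dimensional presentation complex. Here it comes from Theorem 4.1.

*Proof.* Suppose that there is a geometric action. There are three kinds of curves:

- nonseparating curves $a$;
- curves $d$ bounding a one-holed torus without punctures;
- curves $e$ bounding a twice-punctured disc.

Each of the first two kinds forms a single orbit. Define vectors $\mathbf a=T_a$, $\mathbf d=T_d/12$ and $\mathbf e=T_e/12$.

*The inner products.* The chain relations [FM] give $T_d=(T_aT_b)^6$ for a two-chain $a,b$ in the torus bounded by $d$. They give $T_e=(T_aT_bT_{a'})^4$ for a three-chain $a,b,a'$ on the genus one side of $e$. Twists satisfying a braid relation have the same image under any homomorphism to $\mathbb R$. So for disjoint curves, (F1) gives
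$$\langle\mathbf a,\mathbf d\rangle=|\mathbf d|^2,\qquad\langle\mathbf a,\mathbf e\rangle=\langle\mathbf d,\mathbf e\rangle=|\mathbf e|^2.$$

Apply Lemma 3.1 to $C(T_e)/\langle T_e\rangle=\mathrm{PMod}(S_{1,2})$, using (F2):
$$|\mathbf d|^2-|\mathbf e|^2=\tfrac14\big(|\mathbf a|^2-|\mathbf e|^2\big),\qquad
\langle\mathbf a,\mathbf a'\rangle-|\mathbf e|^2=-\tfrac12\big(|\mathbf a|^2-|\mathbf e|^2\big).$$
The first equation shows that $|\mathbf e|$ does not depend on $e$, and we rescale so that it equals $1$. The second applies to any two distinct disjoint nonseparating curves $a,a'$, because one of the annuli between them contains exactly two punctures.

The three-punctured disc bounded by $d$ carries a lantern relation $T_d=T_{e_1}T_{e_2}T_{e_3}$. Pairing it with $T_d$ gives $|\mathbf d|^2=3$. Hence, for disjoint curves,
$$|\mathbf a|^2=9,\quad|\mathbf d|^2=\langle\mathbf a,\mathbf d\rangle=3,\quad|\mathbf e|^2=\langle\mathbf a,\mathbf e\rangle=\langle\mathbf d,\mathbf e\rangle=1,\quad\langle\mathbf a,\mathbf a'\rangle=-3 .$$

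*The links.* Vertex links in $\Lambda$ are metric graphs, and their edge lengths are found by orthogonal projection.

In the link of $+d$, each edge joins some $\pm a$ to some $\pm e$. The projected inner product is $1-3\cdot1/3=0$. So this link is bipartite, with all edges of length $\pi/2$.

In the link of $+a$, the edges have types $(d,e)$, $(a',e)$ and $(a',a'')$. After projecting orthogonally to $\mathbf a$, the squared norms of $\mathbf a',\mathbf d,\mathbf e$ are $8$, $2$, $8/9$. The three inner products are $2/3$, $4/3$, $-4$, so the cosines are $1/2$, $1/2$, $-1/2$. Whatever the signs, each edge has length at least $\pi/3$.

*The hexagon.* On $\mathbb R^2/\mathbb Z^2$ take
$$a=\{y=0\},\qquad b=\{x=0\},\qquad c=\{x+y=1/2\}.$$
Any two of these curves meet once. Their complement consists of two triangles and a hexagon. Put one puncture in each region, so that $a,b,c$ fill $S_{1,3}$. Let $d_{ab}$ be the boundary of a regular neighbourhood of $a\cup b$, and define $d_{bc}$ and $d_{ca}$ likewise. Consider the loop in $\Lambda$ through the positive vertices
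$$a,\ d_{ab},\ b,\ d_{bc},\ c,\ d_{ca}.$$

In the link of $d_{ab}$, the vertices $a$ and $b$ are at distance $\pi$.

A curve other than $a$ that has zero intersection with both $a$ and $d_{ab}$ is disjoint from $b$. Similarly for $d_{ca}$ and $c$. Since $a,b,c$ fill, no curve other than $a$ has zero intersection with all of $a$, $d_{ab}$ and $d_{ca}$. So in the link of $a$, a path from $d_{ab}$ to $d_{ca}$ has at least three edges, and hence length at least $\pi$.

The same arguments apply at the other four vertices, so the loop is a closed local geodesic. Its length is $6\arccos(1/\sqrt3)<2\pi$. This contradicts Theorem 4.1. ∎

*Proof of Theorem C.* If $3g-3+n\le1$, the group is finite or virtually free, and so is CAT(0). The group $\mathrm{Mod}(S_{1,2})\cong\bar B_4\times\mathbb Z/2$ is also CAT(0).

The remaining cases in genus zero are Corollary 3.3. The group $\mathrm{Mod}(S_{2,0})$ is not CAT(0), because its quotient by the hyperelliptic involution is $\mathrm{Mod}(S_{0,6})$ [FM].

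Every other surface has a multicurve $A$, possibly empty, whose complement consists of one copy of $S_{1,3}$ and pairs of pants. The centraliser of the twists about $A$, modulo those twists, contains $\mathrm{PMod}(S_{1,3})$ with finite index. Now apply (F2) and Theorem 5.1. ∎

**Lemma 5.2.** *Every standard parabolic subgroup of a CAT(0) spherical Artin group is CAT(0).*

*Proof.* By induction it suffices to treat $A_I$, where $I$ omits a single generator $t$. Let $\Delta$ and $\Delta_I$ be the Garside elements, and put $z_I=\Delta_I^2$. We show that $C(z_I)$ contains $A_I\times\langle\Delta^2\rangle$ with index at most two. The lemma then follows from (F2). This description of the centraliser is known (see [P]), and we include the short argument.

Since $\Delta^2$ is central, it suffices to prove the following: if $g$ and $g^{-1}z_Ig$ are positive, then $g\in A_I\langle\Delta\rangle$. We induct on the length of $g$, for all such $I$ at once. Write $\preceq$ for left divisibility.

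If $g$ begins with a letter of $I$, remove that letter. Otherwise, if $g\neq1$, we have $t\preceq g\preceq z_Ig$. Every generator then divides $z_Ig$, so $\Delta\preceq z_Ig$. Write $\Delta=\Delta_Ir$, so that $t\preceq r\preceq\Delta_Ig$. The same reasoning gives $\Delta\preceq\Delta_Ig$, and hence $r\preceq g$. Since $r^{-1}z_Ir=z_{I'}$ with $I'=\Delta^{-1}I\Delta$, induction applies to $r^{-1}g$ and $I'$. ∎

*Proof of Theorem B.* By Theorem 5.1 and (F2), $A(D_4)$ is not CAT(0). By Lemma 5.2, neither is any spherical Artin group having it as a standard parabolic subgroup.

In type FC, choose a maximal spherical set $I$ of generators containing the given $D_4$. The group acts on the CAT(0) Deligne cube complex [CD], preserving the types of vertices. The neighbours of the vertex $A_I$ are cosets $gA_J$ with $g\in A_I$ and $J\subsetneq I$. None of them is fixed by $z_I$, which is central in $A_I$ and does not lie in $A_J$. The fixed set of $z_I$ is a convex subcomplex, so it is the single vertex $A_I$. Thus $C(z_I)=A_I$, which is not CAT(0), and (F2) finishes the proof. ∎

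## 6. The converse to the Brady–McCammond criterion

Let $L_n$ be the link of the diagonal edge in $|NC_n|$. If $|NC_n|$ is CAT(0), then $L_n$ is CAT(1). If $L_n$ is CAT(1), then so is each $L_k$ with $k\le n$, being an iterated vertex link. In that case $|NC_n|$ and $B_n$ are both CAT(0) [BM, Lemma 5.8, Theorem 5.10, Proposition 8.3].

To prove Theorem D, we therefore assume that $B_n$ is CAT(0), with $n\ge4$, and show that $L_n$ is CAT(1).

### 6.1. Step functions

Let $W$ be a sphere with at least three punctures. A *step function* on $W$ is a locally constant real function on the complement of a multicurve. We consider step functions up to isotopy, and we erase curves across which there is no jump.

The step functions that are constant on each pair of pants of a decomposition $P$ form a Euclidean space $E_P$, in which the indicator functions of the pants are orthonormal. Let $\mathcal F(W)=\bigcup_PE_P$, with the path metric. It splits as $\mathbb R\times\mathcal F_0(W)$, the constants times the functions of sum zero.

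Suppose that $f$ jumps exactly along $A$. Then a neighbourhood of $f$ is isometric to a neighbourhood of the origin in
$$\prod_{U}\mathcal F(U),\tag{4}$$
where $U$ runs over the components of $W\setminus A$.

**Lemma 6.1.** *The space $\mathcal F(W)$ is CAT(0) whenever $W$ has at most $n+1$ punctures.*

*Proof.* By (F2), $\bar B_n$ is CAT(0). Normalise $c=1$ in Proposition 3.2. For a disc $D\subset S_{0,n+1}$ containing $j$ punctures, none of them $\infty$, send
$$\frac{T_{\partial D}}{j(j-1)}\longmapsto\frac{\mathbf 1_D}{j-1}-\frac1{n-1}.$$
This defines a bijection $\mathcal T\to\mathcal F_0(S_{0,n+1})$ that is linear on each $\mathbb R^P$.

On both sides, disjoint discs have inner product $-\frac1{n-1}$. Nested discs have inner product $\frac1{j-1}-\frac1{n-1}$, where $j$ refers to the larger disc. On the left this follows from (F1), (1) and Proposition 3.2. On the right it holds because a disc with $j$ punctures consists of $j-1$ pairs of pants.

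So the bijection is an isometry, and $\mathcal F(S_{0,n+1})$ is CAT(0) by Theorem 4.1. The smaller cases occur as factors of its tangent cones (4). ∎

**Lemma 6.2.** *Let $W$ have at most $n$ punctures, and let $r$ be an oriented simple arc joining two distinct punctures. Let $M_r$ be the set of step functions that are nondecreasing along $r$, when in minimal position. Then $M_r$ is convex in $\mathcal F(W)$.*

*Proof.* Choose a point $z$ dividing $r$ into an initial arc $r_1$ and a final arc $r_2$. Put $W'=W\setminus\{z\}$.

In a pants decomposition $P'$ of $W'$, let $Q$ be the pair of pants containing the puncture $z$. Filling in $z$ turns $Q$ into an annulus, and collapsing that annulus gives a pants decomposition of $W$. Let $\bar g$ be the step function on $W$ obtained in this way from $g\in E_{P'}$. This defines a map
$$\Phi:\mathcal F(W')\to\mathcal F(W)\times\mathbb R,\qquad g\mapsto(\bar g,g(Q)),$$
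which is isometric on each $E_{P'}$. Taking $Q$ to be a neighbourhood of $r_i$ gives a section $s_i$ of $\Phi$, for $i=1,2$. Both $\Phi$ and $s_i$ are 1-Lipschitz, so $s_i$ is an isometric embedding.

By Lemma 6.1, the function
$$h_R(f)=d\big(s_1(f,-R),\,s_2(f,R)\big)$$
is convex, and it is at least $2R$. It therefore suffices to show that, for $R>\max|f|$, we have $h_R(f)=2R$ if and only if $f\in M_r$.

Suppose that $f\in M_r$. Increase the value at $z$ from $-R$ to $R$ while sliding $z$ along $r$. When this value lies between two successive values of $f$ along $r$, take $Q$ to be a thin annulus about the intervening curve, punctured at $z$. This gives a path of length $2R$ from $s_1(f,-R)$ to $s_2(f,R)$.

For the converse, let $g\in E_{P'}$. Homotope $r_1$ in $W$, fixing its ends, so that it meets $P'$ minimally. List the values of $g$ on the successive pants it visits, omitting all visits to $Q$ except the last. Call $g$ *rising* if this list is nondecreasing.

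This property does not depend on $P'$. That is clear if $g$ jumps across every boundary curve of $Q$, for then $g$ determines $Q$. Otherwise, note that each omitted visit crosses the annulus $Q\cup\{z\}$. It is therefore adjacent to a visit with the same value, and the omissions make no difference.

Now suppose that $h_R(f)=2R$. The geodesic from $s_1(f,-R)$ to $s_2(f,R)$ is piecewise linear, and $\Phi$ maps it isometrically to $\{f\}\times[-R,R]$. So on each piece only $g(Q)$ changes, and it increases. This preserves the property of being rising. The function $s_1(f,-R)$ is rising, since its list has one entry. Hence $s_2(f,R)$ is rising. Its list consists of the values of $f$ along $r$, followed by $R$, so $f\in M_r$. ∎

### 6.2. Proof of Theorem D

Realise $S=S_{0,n+1}$ as $\mathbb C$ minus the $n$th roots of unity. Let $r_1,\dots,r_n$ be the radial rays from these punctures to $\infty$, and put
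$$K=\bigcap_jM_{r_j}\subset\mathcal F(S).$$

We first identify $K$. Let $f\in K$. Each jump curve of $f$ separates $S$, so its successive crossings with a ray have opposite directions. By monotonicity it meets each ray at most once, and $f$ increases outwards across it. Cutting along the rays shows that such a curve is isotopic to the boundary of a neighbourhood of the convex hull of the punctures it encloses. Conversely, every step function that increases outwards across curves of this kind lies in $K$.

The sublevel sets of $f\in K$ therefore form a chain of noncrossing partitions. In a maximal chain, each step adds one pair of pants. So the functions belonging to a maximal chain form the Euclidean cone
$$\{t_1\le\dots\le t_{n-1}\}\subset\mathbb R^{n-1}.$$
This is the tangent cone of an orthoscheme along its diagonal, and these cones are glued along common subchains. Thus $K$, with its path metric, is $\mathbb R\times\mathrm{Cone}(L_n)$.

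Let $f\in K$ be nonconstant. Each component $U$ in (4) has at most $n$ ends. Each nonempty $r_j\cap U$ is an arc joining two distinct ends of $U$. Near $f$, membership in $K$ means monotonicity along each of these arcs. By Lemma 6.2, $K$ is convex in a neighbourhood of $f$.

Hence $L_n$ is a locally convex subspace of the unit sphere of $\mathcal F_0(S)$, which is CAT(1) by Lemma 6.1. So $L_n$ is locally CAT(1) and has no closed local geodesic shorter than $2\pi$. Since it is compact, it is CAT(1) [BH, II.4.16]. ∎
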